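# Saturation for Spin(2n), and saturation factors for all simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kapovich–Millson saturation conjecture for Spin(2n), for every n. For an arbitrary simple group we prove that the least common multiple k of the coefficients of the highest root is a saturation factor; the known general bound was k². No computer calculation is used.

## 1. Introduction

Let G be a simple, simply connected complex group with root lattice Q. The triples of dominant weights (λ,μ,ν) with V(ν) ⊂ V(λ)⊗V(μ) form a finitely generated semigroup. Let Γ be the real cone that it spans. A triple of dominant weights lies in Γ exactly when V(Nν) ⊂ V(Nλ)⊗V(Nμ) for some N ≥ 1. Call such a triple *admissible* if also λ+μ−ν ∈ Q. An integer d is a *saturation factor* if V(dν) ⊂ V(dλ)⊗V(dμ) for every admissible triple.

The cone Γ is cut out by the Belkale–Kumar inequalities [BK06], which Ressayre proved irredundant [R]. The remaining problem is to recover the semigroup from the cone. Kapovich and Millson [KM06] conjectured that 1 is a saturation factor whenever G is simply laced. To my knowledge, the best previous results are these.

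* The conjecture holds in type A (Knutson–Tao [KT]). It was verified by computer for Spin(8) (Kapovich–Kumar–Millson [KKM]) and for Spin(10) and Spin(12) (Kiers [Ki]).
* Saturation holds for Newell–Littlewood numbers, which are the multiplicities in the stable range (Min [M]).
* The factor 2 works for Sp(2n) and SO(2n+1) [BK10], for weights of SO(2n) [Sa], and for Spin(2n+1) [HS]. The factors 2 and 3 work for G₂ [KM06].
* For every G the factor k² works, where k is the least common multiple of the coefficients of the highest root [KM08].

**Theorem 1.** *Let G = Spin(2n). Then V(ν) ⊂ V(λ)⊗V(μ) for every admissible triple.*

**Theorem 2.** *Let G be any simple group, and let a be the largest coefficient of its highest root. For every admissible triple there is an integer d with 1 ≤ d ≤ a and V(dν) ⊂ V(dλ)⊗V(dμ). In particular, k is a saturation factor.*

| | Spin(2n), n ≥ 7 | F₄ | E₆ | E₇ | E₈ |
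|---|---|---|---|---|---|
| previous factor | 4 | 144 | 36 | 144 | 3600 |
| new factor | **1** | 12 | 6 | 12 | 60 |

In type A, Theorem 2 is the Knutson–Tao theorem, which we do not assume. We do not settle the conjecture for E₆, E₇ or E₈.

Theorem 1 has two consequences through known reductions.

1. Kostant's conjecture holds in type D: V(ν) ⊂ V(ρ)⊗V(ρ) for every dominant ν ≤ 2ρ. This follows by [CKM]; the conjecture is listed as open in [BJ].
2. A structure constant of the spherical Hecke algebra of split PSO(2n) is nonzero exactly when its triple is admissible. This follows by [KLM, §9.4], as in [KKM] for n = 4.

**Method.** We work with *trajectories*, a form of the Hecke paths of [KM08]. An extremal choice, in the spirit of the largest lifts of [KT], gives a trajectory whose jumps are linearly independent roots (§3). This proves Theorem 2. In type D the jumps form a signed graph, and the only obstruction to integrality is a pair of odd cycles. We show that the two cycles can be joined by one more jump, which can then be slid to an integral position (§5). Repairing a pair of odd loops at a crossing is also the idea of [M].

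## 2. Trajectories

Let Φ be a root system spanning a Euclidean space E, with Weyl group W and fixed positive roots. An *inversion* of w is a positive root γ with wγ < 0. In that case ws_γ < w in the Bruhat order, and γ is the *label* of this step. For x ∈ E, let w_x be the shortest element with w_x x dominant. Its inversions are the positive γ with ⟨x,γ^∨⟩ < 0.

A *guide* is a piecewise linear path π: [0,1] → E with rational breakpoints, dominant velocities and π(0) = 0. Put μ = π(1), and let λ, ν be real dominant vectors.

**Definition.** A *trajectory* from λ to ν along π consists of a point o₀ ∈ Wλ, positive roots γ₁,…,γ_r and times 0 ≤ t₁ ≤ … ≤ t_r ≤ 1, with the following property. Put

$$h_j=\langle\pi(t_j),\gamma_j^\vee\rangle,\qquad m_j=-\langle o_{j-1},\gamma_j^\vee\rangle-h_j,\qquad o_j=o_{j-1}+m_j\gamma_j .$$

Then all m_j ≥ 0, and o_r+μ ∈ Wν.

Thus the point x(t) = o_j+π(t) drifts along π, and at time t_j it *jumps* by the reflection s_{γ_j}, from the negative side to the positive side. We call m_j the *size* and h_j the *level* of the jump, and Σm_jγ_j the *displacement*.

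Suppose that λ, μ, ν are weights with λ+μ−ν ∈ Q. Then the displacement lies in Q. All sizes lie in ℤ if and only if all levels do, and then the trajectory is *integral*. *Half-integral* is defined in the same way with ½ℤ.

A trajectory has two other descriptions.

**The unfolded path.** Put σ_j = s_{γ_j}⋯s_{γ₁} and β_j = σ_j⁻¹γ_j. The path y(t) = σ_j⁻¹x(t) is continuous, and

$$y(t)=o_0+\pi(t)+\sum_{t_j\le t}\big(\langle\pi(t),\gamma_j^\vee\rangle-h_j\big)\beta_j. \tag{2.1}$$

At time t_j its velocity is reflected in β_j, and ⟨y(t_j),β_j^∨⟩ = m_j. The β_j generate the same lattice as the γ_j.

**The shadow.** A *descending path* is a path p in the dominant chamber with p′ = w(t)π′, where w(t) is weakly decreasing in the Bruhat order. Along a trajectory w_{x(t)} weakly decreases, so its *shadow* w_{x(t)}x(t) is a descending path from λ to ν. Conversely, a descending path gives a trajectory x = w(t)⁻¹p once each step of w(t) is refined into Bruhat covers. A trajectory obtained in this way is called *tight*. Some of its jumps may have size zero.

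We use the following published results.

**(L)** ([L95], [L96, Theorem 10.1].) Let π be a concatenation of straight segments μ₁,…,μ_q, each a dominant weight, and let λ, ν be dominant weights. Then V(ν) ⊂ V(λ)⊗V(μ) if and only if some descending path from λ to ν is an LS path over each segment. The LS condition says that, at a break at parameter t ∈ (0,1) of the segment μ_c, the two directions are joined by a chain of covers in W/W_{μ_c} whose labels satisfy t⟨μ_c,γ^∨⟩ ∈ ℤ.

**(D1)** ([D93].) For u ≤ w and any reflection order on the positive roots, there is a chain of covers from w down to u with increasing labels. The same holds with left multiplication in place of right multiplication.

**(D2)** ([D91, §2].) The subgroup generated by the reflections in the labels of a maximal chain of a Bruhat interval does not depend on the chain.

**(K)** (Kirwan–Ness; see [Ku].) A triple (λ,μ,ν) lies in Γ if and only if X₁+X₂ = X₃ for some X₁, X₂, X₃ in the adjoint orbits of λ, μ, ν under the compact form of G.

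**Lemma 2.1.** *A trajectory from λ to ν along π exists if and only if (λ,μ,ν) ∈ Γ.*

*Proof.* The pairs (λ,ν) joined by a descending path form a finite union of rational polyhedra, so we may assume that λ and ν are rational. If the triple is in Γ, rescale and apply (L). Conversely, choose a descending path with rational break times. Rescale so that all pieces of π between breaks are dominant weights. Then the LS condition is empty and (L) applies. ∎

**Lemma 2.2.** *In the setting of (L), if there is a tight integral trajectory, then V(ν) ⊂ V(λ)⊗V(μ).*

*Proof.* Consider a cover w > u occurring at parameter t of the segment μ_c. Its label lies in R = {γ : t⟨μ_c,γ^∨⟩ ∈ ℤ}. This is a root subsystem containing the roots orthogonal to μ_c. Let w̄, ū be the minimal representatives modulo W_{μ_c}. There is a maximal chain from w through u to ū with labels in R. By (D2), every maximal chain from w to ū has labels in R. One of these passes through w̄ and then stays among minimal coset representatives. This gives the LS condition. ∎

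## 3. Independent jumps

**Proposition 3.1.** *If (λ,μ,ν) ∈ Γ, then along any guide there is a tight trajectory whose jumps of positive size have linearly independent roots.*

*Proof.* There are finitely many combinatorial types of tight trajectories, so the assertion passes to limits. Replacing π(t) by π(t)+εtρ and ν by ν+ερ, we may assume that all velocities of π are regular. The set of (λ,ν) with (λ,μ,ν) ∈ Γ is convex. It has interior points, as one sees by taking λ far from the walls. So we may also assume that (λ,ν) avoids any given finite set of hyperplanes.

*Step 1: an extremal path.* Among descending paths from λ to ν, minimize the time spent by w(t) at the greatest length, then the time at the next length, and so on. The resulting path p has the following property.

> (E) No descending path from λ to ν agrees with p up to a time t > 0 and changes w at t, while p does not change w at t.

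Write p as the shadow of a trajectory all of whose jumps have positive size and occur in (0,1). Group the jumps into *clusters* according to their times τ₁ < … < τ_q. Between clusters the unfolded path has velocity g_cπ′ with g_c ∈ W. Since the sizes are positive, each cluster can be shifted slightly in time. This changes the endpoint but preserves the other conditions.

Call a cluster *free* if τ_c is not a breakpoint of π. Delaying a free cluster by s changes y(1) by s·d_c, where d_c = (g_{c−1}−g_c)π′(τ_c).

For each of the finitely many combinatorial types, (λ,ν) is an affine function of λ and the times of the free clusters. By genericity this map is onto, so the d_c span E. They are also independent. Otherwise a relation, taken with the appropriate sign, would move the first cluster involved to an earlier time and keep the endpoint, contradicting (E). So the affine map is bijective. By genericity again, every point p(τ_c) is regular.

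In particular, any small change e of the endpoint is cancelled by a unique vector θ(e) of delays of the free clusters, and θ is linear.

*Step 2: each cluster is free and is a cover.* Fix a cluster c, at which w(t) drops from w to u. Let v⁻ and v⁺ be the velocities of π just before and just after τ_c. We claim that

$$(u-w)v^+=\sum_z a_z\,(z-w)v^-,\qquad a_z\ge0, \tag{3.1}$$

where z runs over the elements of [u,w] covered by w.

A descending step z → s_βz adds a positive multiple of the positive root β to zv^±. Let ξ be a generic linear form that is positive on (u−w)v⁺. Apply (D1) to a reflection order in which the roots with ξ > 0 come first. Some step of the chain has ξ(β) > 0, so the first step does. Hence ξ is positive on some (z−w)v⁻. Now (3.1) follows by separation.

Near τ_c we have y = gp for some g ∈ W. Because p(τ_c) is regular, we may replace the direction w by z during a short time s just before the cluster. This changes the endpoint by s·e_z, where e_z = g(z−w)v⁻. We cancel this change by the delays s·θ(e_z).

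By (E), the components of θ(e_z) belonging to clusters before c form a lexicographically nonnegative vector. The same is true of θ(e), where e = g(w−u)v⁺ is the effect of delaying the cluster c. By (3.1),

$$\theta(e)+\sum_z a_z\theta(e_z)=0.$$

So these earlier components vanish whenever a_z > 0.

If c is not free, the modification for any such z contradicts (E). So c is free and θ(e)_c = −1. The direction z then begins at time τ_c+s(θ(e_z)_c−1), and

$$\sum_z a_z\big(\theta(e_z)_c-1\big)=1-\sum_z a_z .$$

Suppose that w does not cover u. Then 0 < ⟨(z−w)v⁻,ρ⟩ < ⟨(u−w)v⁻,ρ⟩ for every z. Since v⁻ = v⁺, (3.1) gives Σa_z > 1. So some z with a_z > 0 begins before τ_c, contradicting (E).

Thus each cluster is a single cover, and d_c is a multiple of its root β_c. These roots are independent by Step 1. All other changes of w(t) are wall crossings of x(t), and these refine into covers of size zero. ∎

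**Proof of Theorem 2.** Apply Proposition 3.1 to π(t) = tμ. Let Λ be the lattice generated by the roots of the jumps of positive size. Let U be its real span and Ψ = Φ∩U. The displacement lies in Q∩U = ℤΨ. Let d be its order in ℤΨ/Λ.

A character of ℤΨ/Λ has the form exp(2πi⟨z,·⟩), where z ∈ U is integral on a spanning set of roots of Ψ. Under the affine Weyl group of Ψ, such a z is conjugate to a vertex of the fundamental alcove. So on each irreducible component of Ψ, the order of the character is 1 or a coefficient of the highest root of that component. As Ψ is parabolic, at most one component is not of type A, and its coefficients are at most a. Hence d ≤ a.

Multiply the trajectory by d. By independence of the roots it becomes integral, and Lemma 2.2 applies. Finally, every integer between 1 and a divides k. ∎

## 4. In type D, integral trajectories suffice

From now on Φ = D_n = {±e_i±e_j}, and we identify roots with coroots. For an inversion γ of w,

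$$\ell(w)-\ell(ws_\gamma)=1+2\,\#\{\{\alpha,\beta\}:\ \alpha+\beta=\gamma,\ \ \alpha,\beta\text{ inversions of }w\}. \tag{4.1}$$

Indeed, s_γ permutes the positive roots other than γ and its positive summands. In each pair of positive roots with α+β = γ, the number of inversions either stays 1 or drops from 2 to 0.

Write the dominant weight μ as a sum of fundamental weights. Let π₀ be the concatenation of the corresponding segments, which we call *columns*.

**Proposition 4.1.** *Let λ, ν be dominant weights. If there is an integral trajectory from λ to ν along π₀, then V(ν) ⊂ V(λ)⊗V(μ).*

*Proof.* The *base point* o of a column is the position x after all jumps at the initial time of the column. It is a weight. Choose an integral trajectory maximizing the sum of ⟨o,ρ⟩ over all columns, and delete its jumps of size zero.

Fix a column ω and parametrize it by t ∈ [0,1]. A jump with 0 < t < 1 has either γ ⊥ ω, or ⟨ω,γ⟩ = 2 and t = ½. Jumps with γ ⊥ ω can be retimed, keeping their order, without changing any size. So we may put all interior jumps at t = ½. If ω is minuscule, we could move them all to t = 0, so by maximality there are none.

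Otherwise ω = e₁+…+e_k with 2 ≤ k ≤ n−2. Call a root *even* or *odd* according to the parity of its product with ω. The even roots form D_k×D_{n−k}. Interior jumps in D_{n−k} commute with the others and could be moved to t = 0. So all interior jumps lie in D_k.

*Claim.* No interior jump γ is a sum α+β of odd positive roots that are both negative on x just before the jump.

Suppose that one is. Then α = e_i−f and β = e_j+f, where i,j ≤ k and f = ±e_l with l > k. Let Ψ be the system D_{k+1} on e₁,…,e_k,f. Put z = (ω+f)/2 and x̃ = x+f/2. The interior jumps act on x̃ by the same reflections, with the same sizes.

Any sequence of reflections of x̃ in positive roots δ ∈ Ψ, each from the negative to the positive side, has integer sizes. Such a reflection is a jump of level ⟨z,δ⟩ within the column. So it can be performed

* at t = 0 if δ = e_i−f,
* at t = ½ if δ ∈ D_k,
* at t = 1 if δ = e_i+f.

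There is a reflection order on Ψ listing these three kinds of roots in this order. By (D1), any such sequence can be replaced by a *sorted* one, with the same initial and final points, in which the three kinds occur in this order.

Just before the jump γ we have b = ⟨x̃,α⟩ ≤ −1 and b′ = ⟨x̃,β⟩ ≤ 0. Replace γ by the three reflections α, γ, β, of sizes −b, −b′, −b. Sort the sequence up to and including α. Since the f-coordinate decreases along this part, the sorted sequence begins with a reflection e_{i′}−f of positive size. Keep that reflection and sort everything after it. We obtain an integral trajectory with a higher base point in this column and the same base points elsewhere. This proves the claim.

Now consider w_{x(t)}. It changes only at the ends of columns and at the midpoints of non-minuscule columns. At the ends, any refinement into covers has integer levels.

At a midpoint, w descends by steps with even labels. By the pairing used for (4.1), such steps never increase the number of odd inversions. That number does not decrease either, by the claim and because odd roots do not vanish on x. So if a step γ is not a cover, then γ = α+β with α, β *even* inversions. We replace it by the three descending steps α, γ, β. Repeating this gives a chain of covers with even labels.

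We have produced a tight integral trajectory, and Lemma 2.2 applies. ∎

## 5. In type D, integral trajectories exist

Call a guide π = (π₁,…,π_n) *generic* if the following hold.

* **(G1)** For each root γ, the function ⟨π,γ⟩ is identically zero or strictly monotone.
* **(G2)** After identifying those that agree up to sign, the functions π_i are linearly independent.
* **(G3)** If two nonzero functions ⟨π,γ⟩ and ⟨π,γ′⟩ take values in ½ℤ at the same time t ∈ (0,1), then they agree up to sign.

**Lemma 5.1.** *If the coordinate μ_{n−1} is positive, every guide ending at μ is a limit of generic guides ending at μ.*

*Proof.* All velocities lie in the smallest face F of the dominant chamber that contains μ. On the span of F, the distinct coordinates up to sign form a basis ξ₁,…,ξ_q of linear forms; here we use μ_{n−1} > 0. Roots restrict to 0, ±ξ_i±ξ_j (i ≠ j) or ±2ξ_i. So proportional nonzero restrictions agree up to sign.

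Move the velocities into the interior of F, subdivide, and perturb the interior vertices. For 0 < t < 1 the path then avoids the finitely many codimension two subspaces that would violate (G3). Conditions (G1) and (G2) hold as well. ∎

**Proposition 5.2.** *For an admissible triple and a generic guide, there is an integral trajectory.*

The proof occupies the rest of this section. We use induction on n, and suppose that there is no integral trajectory. Unless stated otherwise, trajectories run from λ to ν along π.

### 5.1. Two odd components

Suppose that the roots of some trajectory lie in a proper closed subsystem Ψ, and its displacement lies in ℤΨ. Project it to each irreducible component of Ψ.

* In a component of type A, independent roots generate a saturated sublattice. So Proposition 3.1 gives an integral trajectory.
* A component D_m with 4 ≤ m < n is supported on m coordinates, on which π is still generic. So induction applies.

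Superposing the results gives an integral trajectory. Hence **no such Ψ exists**.

In particular, the roots of every trajectory span ℝⁿ, since otherwise we could take Ψ to be all roots in their span.

View n independent roots as the edges of a signed graph on {1,…,n}. Each connected component has exactly one cycle. Its edges generate the lattice of integer vectors of even sum on its vertices. So the lattice generated by the n roots contains 2Q.

Call a jump *degenerate* if its size is 0, its time is 0 or 1, or its root is orthogonal to μ. If there is a degenerate jump, we can remove one without changing the other levels. This is clear in the first two cases. In the third, delete the last jump with γ ⊥ μ and apply s_γ to the rest of the trajectory. We conclude:

> (∗) A trajectory with n jumps has independent roots, which do not generate Q. It is half-integral and has no degenerate jump. A trajectory with n+1 jumps, one of them degenerate, is half-integral.

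Two consecutive simultaneous jumps (γ,m), (γ′,m′) with γ ≠ γ′ can be replaced by another pair, as follows.

| ⟨γ,γ′⟩ | condition | new pair |
|---|---|---|
| 0 | | (γ′,m′), (γ,m) |
| 1 | γ−γ′ > 0 | (γ′,m+m′), (γ−γ′,m) |
| 1 | γ′−γ > 0 | (γ′−γ,m′), (γ,m+m′) |
| −1 | m′ ≥ m | (γ′,m′−m), (γ+γ′,m) |
| −1 | m ≥ m′ | (γ+γ′,m′), (γ,m−m′) |

Each of these *moves* preserves the lattice generated by the roots, and acts on sizes by a matrix in GL₂(ℤ). If the old levels are h and h′, the roots γ, γ′, γ′±γ have levels h, h′, h′±h in the new pair.

Take the trajectory of Proposition 3.1 and delete its jumps of size zero. Call the result **T**. It has n jumps, and its graph is disconnected by (∗). By the first paragraph of this subsection, its displacement has odd sum on every proper nonempty union of components. So there are exactly two components, of sizes n_A and n_B. The roots of T generate a sublattice of index 2 in Q, and together with any root joining the two components they generate Q.

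Simultaneous jumps of T have the same function ⟨π,γ⟩, by (G3). Their inner product is not −1, since γ+γ′ would violate (G3). It is not 1 either: a closest such pair could be made consecutive, and a move would give a degenerate jump. So they are orthogonal. By (G2) they cannot be e_i+e_j and e_i−e_j, so they involve disjoint coordinates. The same holds for their roots β_j.

Consequently the n levels of T can be varied independently by small amounts, reordering simultaneous jumps if necessary. By (2.1), this produces any prescribed small change of y(1). We call this *compensation*.

### 5.2. One more jump would be enough

**Lemma 5.3.** *Every trajectory with n+1 jumps whose roots generate Q is half-integral.*

*Proof.* For such a trajectory, let c be a primitive integer vector with Σc_jγ_j = 0. The displacement lies in Q, so the vector of sizes lies in ℤ^{n+1}+σc for some σ. Choosing the sign of c, we can take 0 ≤ σ ≤ ½. The trajectory is integral if σ = 0, and half-integral exactly when σ ∈ {0,½}.

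Suppose that some value σ < ½ occurs. By compactness there is a least value σ₀, and σ₀ > 0. The set 𝒯 of pairs (trajectory, c) with this value is finite. By (∗), none of these trajectories has a degenerate jump.

Fix a small ε > 0. For each element of 𝒯, replace the sizes m by m−εc. The sizes stay positive and the endpoint is unchanged. By (G1), the new levels h_j(ε) determine times t_j(ε) ∈ (0,1) near t_j. Choose the element of 𝒯 for which (t₁(ε),t₂(ε),…) is lexicographically least.

Suppose that t_j(ε) > t_{j+1}(ε). Then t_j = t_{j+1}, and a move at these two jumps gives another element of 𝒯. At time t_j(ε) we have

$$\langle\pi,\gamma_j\rangle=h_j(\varepsilon),\qquad \langle\pi,\gamma_{j+1}\rangle>h_{j+1}(\varepsilon).$$

The new j-th root is γ_{j+1} or γ_{j+1}±γ_j, so it reaches its perturbed level before t_j(ε). The earlier times are unchanged. This contradicts our choice.

Hence the times t_j(ε) are weakly increasing. They define a trajectory with σ = σ₀−ε, a contradiction. ∎

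So it is impossible to modify T into a trajectory that has one extra jump, joining the two components, and that is not half-integral. We call such a modification *forbidden*.

### 5.3. Strands, and an inequality

Put e_{−i} = −e_i. The 2n functions y_i(t) = ⟨y(t),e_i⟩, for i = ±1,…,±n, are the *strands* of T. The two components colour them A and B.

Between jumps, the velocity of a strand is the derivative of one of the functions ±π_l, which we call its *tag*. For the tags of two non-opposite strands, write v < v′ if v′−v is increasing.

A jump with β = e_i−e_{i′} is an *exchange* (i,i′). This means that y_i ≥ y_{i′}, that the tags of i and i′ are v < v′, and that the two strands swap tags. It is accompanied by its mirror exchange (−i′,−i). Its size is y_i−y_{i′} and its level is (v′−v)(t).

Conversely, a path from Wλ to Wν with initial velocity in Wπ′, whose tags change only by exchanges, is the unfolded path of a trajectory, up to W. All modifications below are performed together with their mirror images.

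There are D = 4n_An_B pairs consisting of an A-strand and a B-strand. Let Z₀ and Z₁ be the numbers of such pairs with equal positions at t = 0 and at t = 1. Let Z be the number with equal tags, which does not depend on t.

**Lemma 5.4.** *Z₀+Z+Z₁ < D.*

*Proof.* Apply Lemma 2.1 and (K) to each component of T. We get real skew matrices X₁+X₂ = X₃ in the orbits of λ, μ, ν, preserving a decomposition ℝ^{2n} = V_A⊕V_B.

No triple X₁+X₂ = X₃ in these orbits commutes with a nonzero element of 𝔰𝔬(2n). Otherwise it would lie in a proper Levi subalgebra. Then (K) and Lemma 2.1 for that subalgebra would give a trajectory whose roots do not span. Hence ℝ^{2n} is a multiplicity-free sum of absolutely irreducible modules for the X_i.

For an orthogonal module U, put

$$\chi(U)=\dim U-\sum_{i=1}^3\dim\ker(X_i|U).$$

If U has no invariants, then χ(U) ≥ 0. This is the additive form of Scott's inequality [Sc]. To see it, consider the complex U → ⊕ im X_i → U, with maps u ↦ (X₁u,X₂u,X₃u) and (u₁,u₂,u₃) ↦ u₁+u₂−u₃. The first map is injective and the second is surjective.

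We have D−Z₀−Z−Z₁ = χ(V_A⊗V_B). This is a sum of nonnegative terms χ(M⊗N), over the constituents M of V_A and N of V_B. Choose M and N nontrivial, of dimensions d and d′. It suffices to show that χ(M⊗N) > 0.

Let **m** and **m**′ list the multiplicities of all eigenvalues of X₁, X₂, X₃ on M and on N. Then χ(M⊗N) = dd′−**m**·**m**′. Neither M nor Λ²M has invariants, so

$$d^2-|\mathbf m|^2=\chi(M\otimes M)=2\chi(\Lambda^2M)+\chi(M)\ge0 .$$

The same holds for N.

Suppose that χ(M⊗N) = 0. By Cauchy–Schwarz, **m**/d = **m**′/d′, |**m**|² = d² and χ(M) = 0.

An irreducible triple with |**m**|² = d² has coprime multiplicities. Indeed, by [CB, Theorem 1] its dimension vector α is a root of a star-shaped quiver, and it satisfies p(α) > Σp(α_i) for every decomposition into two or more positive roots obeying the trace condition. Here p = 1−q, with q the Tits form, and |**m**|² = d² says that q(α) = 0. If α = rδ with r ≥ 2, then δ is such a root, and p(α) = 1 < r = r·p(δ), a contradiction.

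Thus d = d′ and **m** = **m**′. No X_i vanishes on M, so χ(M) = 0 shows that at least two of them have a kernel on M. For a skew matrix with a kernel, the O(d)-orbit and the SO(d)-orbit coincide. So we can replace N by a suitably oriented copy of M without changing any of the three SO(2n)-orbits. The new triple contains M⊕M and commutes with an 𝔰𝔬(2). This was excluded above. ∎

### 5.4. The opposite inequality

For strands i, j of different colours, put f = y_i−y_j and α = e_i−e_j.

**(a)** *We have f(0)f′(0⁺) ≤ 0 and f(1)f′(1⁻) ≥ 0.*

If the strands diverge from distinct initial positions, start with their tags swapped and exchange them at a small positive time. If they converge towards distinct final positions, exchange them just before time 1. After compensation, both modifications are forbidden.

For small s ≠ 0, let y^s be the path obtained by varying the levels of T so that y^s(1) = y(1)+sα. Put f_s = ⟨y^s,α⟩. Then:

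> (†) There are no times t′ < t″ with f_s(t′)/s > 1 ≥ f_s(t″)/s.

Otherwise, let t\* be the first time after t′ with f_s = s. Just before t\* the two strands converge. Follow y^s until t\*, and s_α(y^s−sα) afterwards. This path is continuous, ends in Wν, and has one new exchange, of size |s|. It is forbidden.

**(b)** *The function f does not change sign. It does not vanish on an interval lying between two times at which it is nonzero.*

A sign change contradicts (†). For the second assertion, take a time t\* in the interval at which there is no jump. Then f_s(t\*) = cs for a constant c. If c ≤ 1, give s the sign of an earlier nonzero value of f. If c > 1, give s the sign opposite to a later nonzero value. Both choices contradict (†).

**(c)** *Let (i,i′) be an exchange with tags v < v′. Let j be a strand of the other colour, with tag u at that moment, and suppose that y_i ≥ y_j ≥ y_{i′}.*

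1. *If y_j equals y_i or y_{i′}, then u ∈ {v,v′}.*
2. *We do not have v < u < v′.*
3. *If u ∈ {v,v′} and j takes part in a simultaneous exchange, that exchange also has tags v, v′.*
4. *If u ∈ {v,v′} and y_i > y_j > y_{i′}, then j takes part in a simultaneous exchange.*

For 1, half-integrality and (G3) show that both u−v and u−v′ lie in {0, ±(v′−v)}.

For 2, we may assume by 1 that the positions are distinct. Then the root of the jump is a sum of two positive roots that are both negative on x. By (4.1) the jump is not a cover, contrary to the choice of T.

Statement 3 follows from (G3), because by (G2) neither 2v−v′ nor 2v′−v is a tag.

For 4, suppose not. Passing to mirror images, we may assume that u = v. Replace (i,i′), of level h, by (j,i′) at level h−s followed by (i,j) at level h, with s > 0 small. After compensation this is forbidden.

For an exchange (i,i′), let c be the coefficient of its root e_i−e_{i′} when e_i is expanded in the basis β₁,…,β_n. If the edge lies on the cycle of its component, then c = ½. Otherwise, removing the edge cuts off a tree. Then c = 1 if this tree contains |i|, and c = 0 if it contains |i′|. Call the corresponding strand, i or i′, the *outer* strand of the exchange. A strand is outer for at most one exchange.

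**(d)** *Let (i,i′) and (j,j′) be simultaneous exchanges of different colours with the same tags. Suppose that the intervals [y_{i′},y_i] and [y_{j′},y_j] meet. Then their interiors meet, both exchanges have outer strands, and these two strands coincide on all of [0,1].*

Replacing the two exchanges by (i,j′) and (j,i′) gives another trajectory with n jumps. By (∗) its sizes are positive, so the interiors meet.

Let c and c′ be the coefficients of the two original exchanges. The determinant of the new roots in the old basis is 1−c−c′. By (∗) it is neither 0 nor ±½. So c = c′ ∈ {0,1}. Passing to mirror images, we may assume that i and j are outer.

Suppose that y_i ≠ y_j at this time, say y_i > y_j. Let h be the common level. Replace the two exchanges by

$$(j,i')\text{ at level }h-s,\qquad (i,j)\text{ at level }h,\qquad (j,j')\text{ at level }h+s .$$

The endpoint changes by s(e_{j′}−e_{i′}). This lies in the span of the other n−2 roots, so we can compensate using only their levels. The result is forbidden.

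Hence f = y_i−y_j vanishes just before and just after this time. The expansion of α uses no other edge at |i| or |j|. So f_s = f at earlier times and f_s = f+2s at later times. If f were nonzero at an earlier time, we would contradict (†) by giving s that sign. If f were nonzero at a later time, we would contradict (†) by giving s the opposite sign. This proves (d).

**The count.** Away from the times of jumps, put

$$I(t)=\sum\operatorname{sign}\big(f(t)f'(t)\big),$$

where the sum is over the D pairs of an A-strand and a B-strand. Let P₀ and P₁ be the numbers of pairs for which f vanishes identically near 0 and near 1. By (a),

$$I(0^+)=-(D-Z)+2(Z_0-P_0),\qquad I(1^-)=(D-Z)-2(Z_1-P_1). \tag{5.1}$$

By (b), I changes only at the times of jumps. At such a time, divide the strands of each colour into exchanging pairs and single strands, and perform the exchanges in their given order. Two single strands contribute nothing to the change of I, by (b).

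When no positions coincide, an exchange with tags v < v′ changes the contribution of a strand j of the other colour only if j lies between the exchanging strands and its tag lies in [v,v′]. By (c), only the following two situations remain.

* *A single strand j has tag v or v′ and coincides with one of the two exchanging strands.* Then I increases by 2. The coinciding pair has f ≡ 0 on exactly one side of this time. By (b), this interval of zeros extends to 0 or to 1. Charge 2 to this pair's contribution to P₀ or P₁.

* *Two exchanges (i,i′), (j,j′) of different colours have the same tags.* Then I changes by 2 sign(y_i−y_{j′}) + 2 sign(y_j−y_{i′}). This is 0 if the two intervals are disjoint, and 4 otherwise. In the second case, charge 4 to the pair of outer strands. By (d), this pair is counted in both P₀ and P₁.

No contribution is charged twice. Therefore I(1⁻)−I(0⁺) ≤ 2P₀+2P₁. With (5.1) this gives

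$$D\le Z_0+Z+Z_1,$$

contradicting Lemma 5.4. Proposition 5.2 is proved. ∎

## 6. Proof of Theorem 1

Let (λ,μ,ν) be admissible for Spin(2n). The problem is symmetric in λ, μ and the dual of ν. So we may assume that μ has the largest number ℓ of nonzero coordinates among the three, and that ℓ ≥ 1. By Proposition 4.1, it suffices to find an integral trajectory along the column guide π₀.

**The case ℓ ≥ n−1.** By Lemma 5.1, π₀ is a limit of generic guides. By Proposition 5.2, each of them carries an integral trajectory. Delete the jumps of size zero. The sizes are then positive integers and the displacement lies in a finite set, so only finitely many choices of o₀, roots and sizes occur. A subsequence therefore converges to an integral trajectory along π₀.

**The case ℓ ≤ n−2.** All three weights are partitions with at most ℓ parts. We use two known facts about the real cones.

* The cones Γ of types B_m and C_m coincide in the standard coordinates. This is [KKM, §2.2], and it also follows from Lemma 2.1.
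* For partitions with at most m parts, the cone of type C_m equals the saturated Newell–Littlewood cone [GORY, Theorem 1.1]. The Newell–Littlewood numbers do not depend on m, so membership in this cone does not depend on m ≥ ℓ.

By (K) and the inclusion 𝔰𝔬(2n) ⊂ 𝔰𝔬(2n+1), our triple lies in the cone of B_n. Hence it lies in the cone of B_ℓ. By (K) and the inclusion 𝔰𝔬(2ℓ+1) ⊂ 𝔰𝔬(2ℓ+2), it lies in the cone of D_{ℓ+1}. The root lattice condition is unchanged.

The guide π₀ lies in the first ℓ coordinates. So the argument of the first case gives an integral trajectory along π₀ for D_{ℓ+1}. Appending zero coordinates makes it an integral trajectory for D_n. ∎

## References

[BJ] R. Biswal, S. Jeralds, *Components of V(mρ)⊗V(nρ)*, arXiv:2605.29802.

[BK06] P. Belkale, S. Kumar, *Eigenvalue problem and a new product in cohomology of flag varieties*, Invent. Math. 166 (2006).

[BK10] P. Belkale, S. Kumar, *Eigencone, saturation and Horn problems for symplectic and odd orthogonal groups*, J. Algebraic Geom. 19 (2010).

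[CB] W. Crawley-Boevey, *On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero*, Duke Math. J. 118 (2003).

[CKM] R. Chirivì, S. Kumar, A. Maffei, *Components of V(ρ)⊗V(ρ)*, Transform. Groups 22 (2017).

[D91] M. Dyer, *On the "Bruhat graph" of a Coxeter system*, Compositio Math. 78 (1991).

[D93] M. Dyer, *Hecke algebras and shellings of Bruhat intervals*, Compositio Math. 89 (1993).

[GORY] S. Gao, G. Orelowitz, N. Ressayre, A. Yong, *Newell–Littlewood numbers III: eigencones and GIT-semigroups*, arXiv:2107.03152.

[HS] J. Hong, L. Shen, *Tensor invariants, saturation problems, and Dynkin automorphisms*, Adv. Math. 285 (2015).

[Ki] J. Kiers, *On the saturation conjecture for Spin(2n)*, arXiv:1804.09229.

[KKM] M. Kapovich, S. Kumar, J. Millson, *Saturation and irredundancy for Spin(8)*, arXiv:math/0607454.

[KLM] M. Kapovich, B. Leeb, J. Millson, *The generalized triangle inequalities in symmetric spaces and buildings with applications to algebra*, Mem. Amer. Math. Soc. 192 (2008).

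[KM06] M. Kapovich, J. Millson, *Structure of the tensor product semigroup*, Asian J. Math. 10 (2006).

[KM08] M. Kapovich, J. Millson, *A path model for geodesics in Euclidean buildings and its applications to representation theory*, Groups Geom. Dyn. 2 (2008).

[KT] A. Knutson, T. Tao, *The honeycomb model of GL_n(ℂ) tensor products I: proof of the saturation conjecture*, J. Amer. Math. Soc. 12 (1999).

[Ku] S. Kumar, *A survey of the additive eigenvalue problem*, Transform. Groups 19 (2014).

[L95] P. Littelmann, *Paths and root operators in representation theory*, Ann. of Math. 142 (1995).

[L96] P. Littelmann, *A plactic algebra for semisimple Lie algebras*, Adv. Math. 124 (1996).

[M] J. Min, *Proof of the Newell–Littlewood saturation conjecture*, preprint (2024).

[R] N. Ressayre, *Geometric invariant theory and the generalized eigenvalue problem*, Invent. Math. 180 (2010).

[Sa] S. Sam, *Symmetric quivers, invariant theory, and saturation theorems for the classical groups*, Adv. Math. 229 (2012).

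[Sc] L. Scott, *Matrices and cohomology*, Ann. of Math. 105 (1977).
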